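\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\E{\mathbb{E}}
\def\cR{\mathcal{R}}
\def\ONE{\mathbf{1}}
\def\eps{\varepsilon}
\def\BMO{{\rm BMO}}

\begin{document}

\title[Riesz transforms and the Hardy space on manifolds]
{Riesz transforms do not characterize\\ the Hardy space on doubling manifolds\\ with a Poincar\'e inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
On a complete Riemannian manifold with doubling volume and scale-invariant Poincar\'e inequality,
the Riesz transform maps the Hardy space $H^1$ into $L^1$.
The converse, which on $\R^n$ is a theorem of Fefferman and Stein, is shown to be false.
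In every dimension $n\ge2$ we construct such a manifold carrying an integrable function
which has integrable Riesz transform and is not in $H^1$.
The manifold has bounded geometry, its heat kernel obeys the Gaussian gradient estimate,
and its Riesz transform is bounded on $L^p$ for all $1<p<\infty$.
The Fefferman--Stein decomposition of BMO fails on it as well.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

An integrable function on $\R^n$ belongs to the Hardy space $H^1$ exactly when its Riesz transforms
are integrable \cite{SW, FS}.
The atomic, maximal and square function descriptions of $H^1$ have all been carried over
to manifolds with a doubling measure and a Poincar\'e inequality, see \cite{CW, AMR}.
The purpose of this article is to show that the description by Riesz transforms cannot be carried over.

We work in the following {\bf setting}.

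I. $M$ is a complete, connected, noncompact Riemannian manifold with distance $\rho$ and volume $\mu$,
obeying the {\em doubling condition}
\begin{equation}\label{doubling}
\mu(B(z,\lambda r))\le c_0\lambda^d\mu(B(z,r)),\qquad z\in M,\ r>0,\ \lambda\ge1.
\end{equation}

II. For all balls $B=B(z,r)$ and all Lipschitz functions $u$ the {\em Poincar\'e inequality}
\begin{equation}\label{poincare}
\int_B|u-u_B|\,d\mu\le c_1r\int_{c_2B}|\nabla u|\,d\mu
\end{equation}
holds, where $u_B$ is the mean of $u$ over $B$.
This $L^1$ inequality implies the more commonly assumed $L^2$ one \cite{HK}.

Let $L$ be the nonnegative Laplace--Beltrami operator and $p_t(z,z')$ its heat kernel.
The Riesz transform $\cR=\nabla L^{-1/2}$ is an isometry on $L^2$ and is of weak type $(1,1)$ \cite{CD}.
It is thus defined on $L^1$, and
$$
H^1_\cR(M):=\{f\in L^1:\ |\cR f|\in L^1\},\qquad \|f\|_{H^1_\cR}:=\|f\|_1+\|\cR f\|_1,
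$$
is a Banach space.
Russ \cite{Russ} proved that it contains the atomic Hardy space $H^1(M)$ of Coifman and Weiss.
{\bf The problem} is whether
\begin{equation}\label{problem}
H^1_\cR(M)=H^1(M).
\end{equation}
We refer to Meda and Veronelli \cite{MV} for a discussion of Riesz transform characterizations on manifolds.
To our knowledge neither a proof of (\ref{problem}) nor a counterexample has been available in the above setting.
The closest {\bf earlier results} are these.

$\bullet$ {\em Homogeneous settings.}
Janson \cite{Janson} and Uchiyama \cite{U} determined which systems of homogeneous Fourier multipliers
characterize $H^1(\R^n)$.
Christ and Geller \cite{CG} proved the analogue of (\ref{problem}) on stratified Lie groups.

$\bullet$ {\em Local Hardy spaces.}
The local analogue of (\ref{problem}) holds on manifolds with Ricci curvature bounded from below
and positive injectivity radius \cite{MV}.

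$\bullet$ {\em Exponential volume growth.}
Riesz--Hardy spaces are known to differ from atomic ones on certain nondoubling manifolds and trees \cite{MMVV, Sa}.

Our main result answers the problem in the negative.

\begin{theorem}\label{thm:main}
Let $n\ge2$ and let $\nu:[1,\infty)\to[1,\infty)$ increase to infinity.
There is a complete $n$-dimensional Riemannian manifold $M$ of bounded geometry with the following properties.

$(a)$ Conditions $(\ref{doubling})$ and $(\ref{poincare})$ hold, and
$c^{-1}r^{n-1}\le\mu(B(z,r))\le cr^{n-1}\nu(r)$ for $r\ge1$.

$(b)$ For all $t>0$ and $z,z'\in M$
\begin{equation}\label{gradient}
|\nabla_zp_t(z,z')|\le\frac{c\exp\{-c'\rho^2(z,z')/t\}}{\sqrt t\,\mu(B(z',\sqrt t))},
\end{equation}
and $\cR$ is bounded on $L^p$ for all $1<p<\infty$.

$(c)$ We have
\begin{equation}\label{failure}
\sup\big\{\|f\|_{H^1}:\ f\in H^1\cap L^2,\ \|f\|_1+\|\cR f\|_1\le1\big\}=\infty,
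\end{equation}
and $H^1_\cR(M)$ is strictly larger than $H^1(M)$.
\end{theorem}

So (\ref{problem}) does not follow even from the Gaussian bounds for $p_t$ and $\nabla p_t$
that hold under nonnegative Ricci curvature.
Since the local theorem of \cite{MV} applies to $M$, the obstruction lies at large scales.
The dual statement is the failure of the decomposition $\BMO=L^\infty+\cR^*L^\infty$ of \cite{FS}.

\begin{corollary}\label{cor:BMO}
On the manifold of Theorem~$\ref{thm:main}$ there is $b\in\BMO$ for which no bounded function $b_0$
and bounded vector field $Y$ satisfy
$$
\langle b,f\rangle=\int_M(b_0f+Y\cdot\cR f)\,d\mu\quad\hbox{for all } f\in H^1\cap L^2.
$$
\end{corollary}

The idea is as follows.
The Riesz transform of the Dirichlet Laplacian on $(0,1)$ sends $\sin\pi jy$ to $\cos\pi jy$.
It is an isometry that is not onto, and therefore, unlike the Hilbert transform, it has real approximate fixed points.
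We build a surface which is filled, at a sequence of scales, with loops made of two parallel branches.
Functions that take opposite values on the two branches behave as if they obeyed Dirichlet conditions.
A Riesz product of approximate fixed points placed on the loops then has small $H^1_\cR$ norm and large $H^1$ norm.

In transplanting identities from the interval to the surface we derive one tail bound (Lemma~\ref{lem:tail}) from the heat kernel functional calculus of
Kerkyacharian and Petrushev \cite{KP}, which refines that of \cite{CKP}.
There finite speed of propagation is used to localize the kernels of band limited functions of $\sqrt L$.
The tail bound lets us turn spectral concentration, which is $L^2$ information, into $L^1$ estimates.
In $L^1$ the errors from different loops can simply be added.

Two ideas are borrowed.
The gluing pattern is a large scale version of Laakso's \cite{Laakso},
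and Dirichlet modes on intervals are a known feature of Laakso spaces \cite{RS}.
That a real eigenvector destroys a characterization of $H^1$, by way of a Riesz product,
was observed for martingale transforms by Janson \cite{Janson}.

\smallskip

\noindent
{\bf The organization} of the article is as follows.
\S\ref{sec:background} lists the known facts that we use.
In \S\ref{sec:calculus} we estimate $\sqrt L$ in $L^1$ on localized approximate eigenfunctions.
In \S\ref{sec:surface} we construct the surface and verify the geometric conditions.
\S\ref{sec:loops} deals with functions supported on one loop.
In \S\ref{sec:products} we form the Riesz products and prove the main results.

\smallskip

\noindent
{\bf Notation.}
We write $|E|:=\mu(E)$, $\|\cdot\|_p:=\|\cdot\|_{L^p(\mu)}$, and $\ONE_E$ for the indicator of $E$.
Functions are real-valued.
The letters $c,c'$ denote positive constants that may change from line to line,
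and $\alpha\sim\beta$ means $c^{-1}\beta\le\alpha\le c\beta$.

\section{Background}\label{sec:background}

In this section and the next, $M$ is any manifold obeying (\ref{doubling}) and (\ref{poincare}).

\subsection{Heat kernel and harmonic functions}

The heat kernel is Markovian, and it satisfies Gaussian bounds and a H\"older estimate for all $t>0$.
Functions $v$ harmonic on $2B$ satisfy the mean value inequality
\begin{equation}\label{mean-value}
\sup_B|v|^q\le\frac{c}{|B|}\int_{2B}|v|^q\,d\mu,\qquad q=1,2.
\end{equation}
See \cite{SC} for these facts.
In view of (\ref{mean-value}), the next statement is contained in
\cite[Theorem 1.2]{CJKS} and \cite[Theorem 1.4]{ACDH}.

\begin{proposition}\label{prop:CJKS}
Suppose that for all $z\in M$, $R>0$, and all $v$ harmonic on $B(z,R)$
\begin{equation}\label{lipschitz}
|\nabla v(z)|\le cR^{-1}\sup_{B(z,R)}|v|.
\end{equation}
Then $(\ref{gradient})$ holds. In turn, $(\ref{gradient})$ implies that $\cR$ is bounded on $L^p$, $1<p<\infty$.
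\end{proposition}

\subsection{The Hardy space}

An atom is a function $f$ supported in a ball $B$ with $\int f\,d\mu=0$ and $\|f\|_2\le|B|^{-1/2}$.
The space $H^1$ consists of the sums $\sum\alpha_if_i$ of atoms with $\sum|\alpha_i|<\infty$,
normed by the infimum of $\sum|\alpha_i|$.
We need two facts from \cite{CW}.
First, the dual of $H^1$ is $\BMO$, where $\|b\|_\BMO:=\sup_B|B|^{-1}\int_B|b-b_B|\,d\mu$, and
\begin{equation}\label{duality}
\Big|\int_Mfb\,d\mu\Big|\le c\|f\|_{H^1}\|b\|_\BMO,\qquad f\in H^1,\ b\in L^\infty.
\end{equation}
Second, molecules belong to $H^1$.
That is, $f\in H^1$ whenever $f\in L^2$, $\int f\,d\mu=0$, and for some ball $B$ the norm of $f$ in
$L^2(2^{i+1}B\setminus2^iB)$ is $O(2^{-i}|2^iB|^{-1/2})$.

\subsection{Localization of band limited kernels}

\begin{theorem}\label{thm:KP}\cite[Theorem 3.1]{KP}
Let $h\in C^\infty(\R)$ be supported in $[1/2,2]$ and let $\sigma>0$.
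For every $\delta>0$ the operator $h(\delta\sqrt L)$ has a symmetric kernel, and
$$
|h(\delta\sqrt L)(z,z')|\le\frac{c_\sigma}{|B(z,\delta)|}\Big(1+\frac{\rho(z,z')}{\delta}\Big)^{-\sigma},
\qquad\int_Mh(\delta\sqrt L)(z,z')\,d\mu(z')=0.
$$
\end{theorem}

In \cite{KP} this is stated for $\delta\le1$.
Our hypotheses are invariant under rescaling of the metric, so it holds for all $\delta>0$.

\section{The square root on localized approximate eigenfunctions}\label{sec:calculus}

\begin{lemma}\label{lem:tail}
Let $\phi$ be a Lipschitz function supported in $B=B(z_0,r)$. Then $\sqrt L\phi\in H^1\cap L^2$ and
\begin{equation}\label{tail}
|\sqrt L\phi(z)|\le\frac{c\|\phi\|_1}{\rho\,|B(z_0,\rho)|}\qquad\hbox{if }\ \rho:=\rho(z,z_0)\ge2r.
\end{equation}
\end{lemma}

\noindent
{\bf Proof.}
Choose a smooth $\chi$ supported in $[1/2,2]$ with $\sum_{i\in\Z}\chi(2^it)=1$ for $t>0$, and put $h(t):=t\chi(t)$.
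Since $\phi$ is in the domain $W^{1,2}$ of $\sqrt L$, we have in $L^2$
$$
\sqrt L\phi=\sum_{\delta\in2^\Z}f_\delta,\qquad f_\delta:=\delta^{-1}h(\delta\sqrt L)\phi.
$$
By Theorem~\ref{thm:KP}, $\int f_\delta\,d\mu=0$, and for $\rho\ge2r$
$$
|f_\delta(z)|\le c\|\phi\|_1\,\delta^{-1}|B(z,\delta)|^{-1}(1+\rho/\delta)^{-d-2}.
$$
By (\ref{doubling}) the right-hand side is at most
$c\|\phi\|_1\rho^{-1}|B(z_0,\rho)|^{-1}\min\{\delta/\rho,\rho/\delta\}$.
Summation over $\delta$ gives (\ref{tail}).
It also shows that the series converges in $L^1(M\setminus2B)$, and hence in $L^1(M)$.
Therefore $\int\sqrt L\phi\,d\mu=0$, and $\sqrt L\phi$ is a multiple of a molecule.
$\qed$

\begin{theorem}\label{thm:quasimode}
Let $\phi$ be a Lipschitz function with $|\phi|\le1$, supported in a ball $B$ of radius $r$.
Let $\lambda\ge1/r$ and $0<\eta\le1$, and suppose that for all $\psi\in C_c^\infty(M)$
\begin{equation}\label{quasimode}
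\Big|\int_M(\nabla\phi\cdot\nabla\psi-\lambda^2\phi\psi)\,d\mu\Big|
\le\eta\lambda|B|^{1/2}\big(\|\nabla\psi\|_2+\lambda\|\psi\|_2\big).
\end{equation}
Then
$$
\|\sqrt L\phi-\lambda\phi\|_1\le c\,\eta^{2/(d+2)}\lambda|B|.
$$
\end{theorem}

\noindent
{\bf Proof.}
By completeness, (\ref{quasimode}) extends to all $\psi\in W^{1,2}$.
The integral in it equals $\langle(\sqrt L-\lambda)\phi,(\sqrt L+\lambda)\psi\rangle$.
Take $\psi=(\sqrt L+\lambda)^{-1}f$ with $\|f\|_2=1$.
Then $\|\nabla\psi\|_2\le1$ and $\lambda\|\psi\|_2\le1$, so that
$$
\|\sqrt L\phi-\lambda\phi\|_2\le2\eta\lambda|B|^{1/2}.
$$
Let $K\ge2$. We use this bound and (\ref{doubling}) on $KB$, and (\ref{tail}) outside $KB$:
$$
\|\sqrt L\phi-\lambda\phi\|_1\le cK^{d/2}\eta\lambda|B|+c(Kr)^{-1}|B|\le c\lambda|B|(K^{d/2}\eta+K^{-1}).
$$
It remains to take $K=2\eta^{-2/(d+2)}$.
$\qed$

\section{Construction of the surface}\label{sec:surface}

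\subsection{Definition}

Fix integers $1=\ell_1<\ell_2<\cdots$ such that the ratios $q_k:=\ell_{k+1}/\ell_k$ are integers,
$$
q_k\ge2,\qquad q_k\to\infty,\qquad\nu(\ell_k)\ge2^k\quad(k\ge2).
$$
The {\em level} of an integer $a\ne0$ is $\kappa(a):=\max\{k:\ell_k\mid a\}$, and we set $\kappa(0):=1$.
Any $2\ell_k$ consecutive integers contain one of level $k$.
Let $G:=\bigoplus_{k\ge1}\Z/2\Z$, with generators $e_k$, and let $G_k$ be the subgroup generated by $e_1,\dots,e_k$
(so $G_0=\{0\}$).

Consider the flat cylinder $\R\times\T$, $\T=\R/\Z$, with coordinates $(x,\theta)$.
Take one copy of it, called a {\em sheet}, for each $g\in G$, and cut every sheet along all the slits
$\{a\}\times[0,1/2]$, $a\in\Z$.
For all $a$ and $g$, glue the left bank of the slit at $a$ in the sheet $g$ to the right bank of the slit at $a$
in the sheet $g+e_{\kappa(a)}$.
We obtain a connected Riemann surface $\Sigma$.
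It is a branched cover of the cylinder, and over each endpoint of a slit the covering map has the form $\zeta\mapsto\zeta^2$.

Fix a smooth positive radial function $\omega_*$ on $\R^2\setminus\{0\}$ such that
$$
\omega_*(y)=|y|^{-1}\ \hbox{ near }0,\qquad\omega_*(y)=1\ \hbox{ for }|y|\ge1/8,\qquad\int_{\R^2}(\omega_*-1)\,dy=0.
$$
Place a copy of $\omega_*$ at each endpoint of a slit, extend by $1$, and lift the result to a function $\omega$ on $\Sigma$.
We equip $\Sigma$ with the metric
$$
\omega\,(dx^2+d\theta^2).
$$
Near a branch point this equals $4|d\zeta|^2$, so it is smooth.
Writing $dA:=dx\,d\theta$ on each sheet, we have $d\mu=\omega\,dA$, while Dirichlet integrals are the same as in the flat metric.
Since $\omega\ge c>0$, we have $|\nabla x|\le c$.
The group $G$ acts by isometries which permute the sheets and preserve $x$ and $\theta$.
We denote the action of $e_k$ by $\tau_k$.

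A {\em piece} over $a\in\Z$ is a component of $\{|x-a|\le1/2\}$.
It occupies two sheets, $g$ and $g+e_{\kappa(a)}$.
All pieces are isometric to one compact connected surface of area $2$, which is flat near its four boundary circles.
Hence $\Sigma$ is complete and has bounded geometry.
For a piece $X$ and a boundary circle $C$ of $X$, the Poincar\'e and trace inequalities on $X$ give
\begin{equation}\label{piece}
\|u-u_X\|_{L^q(X)}+|u_C-u_X|\le c\|\nabla u\|_{L^q(X)},\qquad q=1,2,
\end{equation}
where $u_X$ and $u_C$ are means.
The measure $d\mu-dA=(1-\omega^{-1})d\mu$ has bounded density and total mass zero on each piece.
Therefore, for compactly supported Lipschitz $u$,
\begin{equation}\label{neutral}
\Big|\int_\Sigma u\,(d\mu-dA)\Big|\le c\|\nabla u\|_1.
\end{equation}

\subsection{Doubling and the Poincar\'e inequality}

Let $I$ be a set of $r$ consecutive integers.
A {\em box} over $I$ is a component of $\{x\in I+[-1/2,1/2]\}$.
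Its sheets form a coset of the group $H_I$ generated by $e_k$, $k\in K_I:=\{\kappa(a):a\in I\}$.
Put $k(r):=\max\{k:\ell_k\le r\}$.

\begin{lemma}\label{lem:box}
Let $\Omega$ be a box over $I$ and let $u$ be Lipschitz on $\Omega$.

$(a)$ $\Omega$ is $\tau_k$-invariant if $2\ell_k\le r$. Moreover, $|\Omega|\sim r2^{k(r)}$ and ${\rm diam}\,\Omega\le cr$.

$(b)$ $\int_\Omega|u-u_\Omega|\,d\mu\le cr\int_\Omega|\nabla u|\,d\mu$.

$(c)$ If $2\ell_k\le r$ and $u\circ\tau_k=-u$, then $\int_\Omega u^2\,d\mu\le c\ell_k^2\int_\Omega|\nabla u|^2\,d\mu$.
\end{lemma}

\noindent
{\bf Proof.}
The set $K_I$ contains every $k$ with $2\ell_k\le r$, in particular every $k<k(r)$.
It contains at most one $k>k(r)$, because $I$ contains at most one multiple of $\ell_{k(r)+1}$.
This gives the invariance and $|\Omega|=r\cdot\#H_I\sim r2^{k(r)}$.
It also gives
\begin{equation}\label{sum-levels}
\sum_{k\in K_I}r_k\le3r,\qquad\hbox{where } r_k:=\min\{\ell_k,r\}.
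\end{equation}
If $k\in K_I$, every $a\in I$ is within $2r_k$ of an element of $I$ of level $k$.
Travel along the line $\theta=3/4$ does not change the sheet.
Hence $\tau_k$ moves the points of $\Omega$ by at most $cr_k$, and the bound on the diameter follows from (\ref{sum-levels}).

For $a\in I$ and a sheet $g$ of $\Omega$, let $u(a,g)$ be the mean of $u$ over the piece over $a$ that meets the sheet $g$.
By (\ref{piece}),
$$
D_q:=\sum_g\sum_{a,a+1\in I}|u(a+1,g)-u(a,g)|^q\le c\int_\Omega|\nabla u|^q\,d\mu,\qquad q=1,2.
$$
The difference $u(a,g)-u(a,g+e_k)$ vanishes when $\kappa(a)=k$.
Telescoping to the nearest such $a$, we get for $k\in K_I$
\begin{equation}\label{flip}
\sum_{a,g}|u(a,g)-u(a,g+e_k)|^q\le cr_k^qD_q.
\end{equation}
With $q=2$, this and (\ref{piece}) prove (c).

Let $\bar u(a)$ be the mean of $u(a,g)$ over $g$.
We average over one generator of $H_I$ at a time, each averaging being a contraction in $\ell^1$.
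By (\ref{flip}) and (\ref{sum-levels}) this gives $\sum_{a,g}|u(a,g)-\bar u(a)|\le crD_1$.
Also $\sum_{a,g}|\bar u(a)-\bar u(a')|\le rD_1$ for any fixed $a'\in I$.
These two estimates and (\ref{piece}) prove (b).
$\qed$

\begin{proposition}\label{prop:PI}
The surface $\Sigma$ obeys $(\ref{doubling})$ and $(\ref{poincare})$, and
$|B(z,r)|\sim r2^{k(r)}\le2r\nu(r)$ for $r\ge1$.
\end{proposition}

\noindent
{\bf Proof.}
Balls of bounded radius are covered by bounded geometry.
Let $r$ be large.
Since $x$ is Lipschitz, $B(z,r)$ lies in a box over at most $cr$ integers.
By Lemma~\ref{lem:box}\,(a) it contains a box over at least $c'r$ integers.
As $k(2r)\le k(r)+1$, all claims follow from Lemma~\ref{lem:box}\,(a),\,(b).
$\qed$

\subsection{The gradient estimate}

This subsection is needed only for part (b) of Theorem~\ref{thm:main}.

\begin{proposition}\label{prop:lipschitz}
Harmonic functions on $\Sigma$ obey $(\ref{lipschitz})$.
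\end{proposition}

We first treat functions that do not feel the slits of low level.

\begin{lemma}\label{lem:invariant}
Let $z\in\Sigma$ and $0<s\le\ell_k/2$.
Let $W\ni z$ be a union of components of $\{|x-x(z)|<s\}$, and let $v$ be harmonic on $W$ with $|v|\le1$.
If $W$ and $v$ are $G_{k-1}$-invariant, then $|\nabla v(z)|\le c/s$.
\end{lemma}

\noindent
{\bf Proof.}
For $s\le10$ this is interior regularity, so let $s>10$ and put $x_0:=x(z)$.
The function $v$ descends to a harmonic function on the Riemann surface $W/G_{k-1}$,
on which the slits of level less than $k$ have disappeared.
The interval $|x-x_0|<s$ contains at most one multiple $a$ of $\ell_k$.
So the component $W_0$ containing the image of $z$ is either a flat cylinder or two flat cylinders glued along the slit at $a$.

For $1\le t\le s/2$ let $E(t)$ be the Dirichlet integral of $v$ over $W_0\cap\{|x-x_0|<t\}$.
Call $t$ admissible if there is no slit, or if $\big|t-|a-x_0|\big|\ge1$.
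For such $t$ this region is bounded by at most four circles $C$.
Each of them lies in a cylinder of length at least $s/2$ that contains no slit.
On that cylinder the mean of $v$ over $\theta$ is an affine function of $x$ bounded by $1$.
Hence the outward flux $\beta_C:=\int_C\partial_nv\,d\theta$ obeys $|\beta_C|\le4/s$.
By Green's formula,
$$
E(t)=\sum_Cv_C\beta_C+\sum_C\int_C(v-v_C)\,\partial_nv\,d\theta.
$$
The second sum is at most $E'(t)$ by Wirtinger's inequality.
On each component of the region the fluxes add up to zero.
Within a component the means $v_C$ differ by at most $c(tE(t))^{1/2}$,
by the Cauchy--Schwarz inequality along the cylinders and by (\ref{piece}) across the slit.
So the first sum is at most $cs^{-1}(tE(t))^{1/2}$, and
$$
E(t)\le2E'(t)+ct/s^2\qquad\hbox{for admissible }t.
$$
Let $2\vartheta(t)$ be the measure of the admissible part of $[1,t]$, so that $2\vartheta(t)\ge t-3$.
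Since $E'\ge0$, we have $(e^{-\vartheta}E)'\ge-ce^{-\vartheta}t/s^2$ almost everywhere on $[1,s/2]$.
Caccioppoli's inequality gives $E(s/2)\le c$. Therefore
$$
E(1)\le ce^{-s/4}+cs^{-2}\le cs^{-2}.
$$
A small ball of fixed radius about $z$ meets boundedly many sheets.
Interior regularity on that ball yields $|\nabla v(z)|\le cE(1)^{1/2}\le c/s$.
$\qed$

\medskip

\noindent
{\bf Proof of Proposition~\ref{prop:lipschitz}.}
We may assume that $R$ is large and $|v|\le1$ on $B(z,R)$.
Let $a_0$ be an integer nearest to $x(z)$.
Choose a box $\Omega$ over $\{a:|a-a_0|\le r\}$ with $z\in\Omega\subset B(z,R)$ and $r\sim R$.
Let $k_0$ be the largest $k$ with $2\ell_k\le r$, so that $\Omega$ is $G_{k_0}$-invariant.
Denoting by $P_k$ the average over $G_k$, write
$$
v=P_{k_0}v+\sum_{k=1}^{k_0}v_k,\qquad v_k:=P_{k-1}v-P_kv.
$$
All terms are harmonic in $\Omega$ and bounded by $1$.
Lemma~\ref{lem:invariant} with $k=k_0+1$ and $s=r/4$ gives $|\nabla P_{k_0}v(z)|\le c/r$.

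The function $v_k$ is $G_{k-1}$-invariant and $v_k\circ\tau_k=-v_k$. We claim that
\begin{equation}\label{decay}
|v_k|\le ce^{-c'r/\ell_k}\qquad\hbox{on }\ \Omega\cap\{|x-x(z)|<\ell_k/2\}.
\end{equation}
Put $\Omega(t):=\Omega\cap\{|x-a_0|\le t+1/2\}$, and let $A$ be a large fixed integer.
The claim is trivial if $A\ell_k>r$.
Otherwise, for integers $t$ with $\ell_k\le t\le r-A\ell_k$,
Lemma~\ref{lem:box}\,(c) and Caccioppoli's inequality give
$$
\int_{\Omega(t)}v_k^2\,d\mu\le c\ell_k^2\int_{\Omega(t)}|\nabla v_k|^2\,d\mu
\le cA^{-2}\int_{\Omega(t+A\ell_k)}v_k^2\,d\mu.
$$
We choose $A$ so that $cA^{-2}\le1/2$ and iterate, which gives
$\int_{\Omega(A\ell_k)}v_k^2\,d\mu\le c2^{-r/(A\ell_k)}|\Omega|$.
For $A$ large, the balls of radius $\ell_k$ centered in the set in (\ref{decay}) lie in $\Omega(A\ell_k)$.
Their measure is at least $c(\ell_k/r)^d|\Omega|$.
Thus (\ref{decay}) follows from (\ref{mean-value}).

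By (\ref{decay}) and Lemma~\ref{lem:invariant} with $s=\ell_k/2$, we have
$|\nabla v_k(z)|\le c\ell_k^{-1}e^{-c'r/\ell_k}$.
Since $\ell_{k+1}\ge2\ell_k$, these bounds add up to at most $c/r$.
$\qed$

\section{Functions supported on a loop}\label{sec:loops}

\subsection{Cells and loops}

A {\em cell of level $k$} is a component $Q$ of a strip $\{a<x<a+\ell_k\}$ with $a\in\ell_k\Z$.
Its sheets form a coset of $G_{k-1}$, and $|Q|=2^{k-1}\ell_k$ because $\omega_*$ is radial.
Up to a null set, a cell of level $k+1$ is the union of $2q_k$ cells of level $k$.
We define almost everywhere on $\Sigma$
$$
y_k:=\hbox{the fractional part of }x/\ell_k,\qquad s_k:=(-1)^{g_k}\ \hbox{ on the sheet }g=(g_1,g_2,\dots).
$$
The signs $s_j$ with $j\ge k$ are constant on each cell of level $k$.

A {\em loop of level $k$} is a set $\Gamma=Q\cup\tau_kQ$, where $Q$ is a cell of level $k$.
It is {\em regular} if both $a$ and $a+\ell_k$ have level $k$.
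In that case the two cells are joined at both ends.
For $k\ge2$ the irregular loops of level $k$ occupy the fraction $2/q_k$ of each cell of level $k+1$.

\begin{proposition}\label{prop:loop}
Fix $j\ge1$. Let $\Gamma$ be a regular loop of level $k$, and set
$$
\phi:=\ONE_\Gamma\,s_k\sin(\pi jy_k),\qquad\lambda:=\pi j/\ell_k.
$$
Then $\|\lambda^{-1}\sqrt L\phi-\phi\|_1=o(|\Gamma|)$ as $k\to\infty$, uniformly in $\Gamma$.
\end{proposition}

\noindent
{\bf Proof.}
The function $\phi$ is Lipschitz on $\Sigma$, with $|\phi|\le1$ and $|\nabla\phi|\le c\lambda$.
By Lemma~\ref{lem:box} it is supported in a ball $B$ of radius $c\ell_k$, $c\ge1$,
with $|B|\sim|\Gamma|=2^k\ell_k$.
By Theorem~\ref{thm:quasimode} it suffices to verify (\ref{quasimode}) with $\eta=c_j\ell_k^{-1/2}$.

Let $\Gamma$ lie over $(a,a+\ell_k)$ and let $\psi\in C_c^\infty(\Sigma)$. On this interval define
$$
\Phi(x):=\sin\lambda(x-a),\qquad\Psi(x):=\sum_g(-1)^{g_k}\int_\T\psi(x,\theta,g)\,d\theta,
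$$
the sum being over the $2^k$ sheets of $\Gamma$.
Crossing a slit inside $\Gamma$ permutes these sheets and preserves $g_k$.
Hence $\Psi$ is continuous, and it belongs to $W^{1,2}(a,a+\ell_k)$.
By the conformal invariance of the Dirichlet integral and integration by parts,
$$
\int_\Sigma\nabla\phi\cdot\nabla\psi\,d\mu=\int_a^{a+\ell_k}\Phi'\Psi'\,dx
=\lambda^2\int_\Sigma\phi\psi\,dA+\big[\Phi'\Psi\big]_a^{a+\ell_k}.
$$

Since $a$ has level $k$, the sheets $g$ and $g+e_k$ meet in one piece $X$ over $a$.
The mean of $\psi(x,\cdot,g)$ changes by at most $\|\nabla\psi\|_{L^2(X)}$ as $x$ runs over $(a,a+1/2]$.
So by (\ref{piece}) the two sheets together contribute at most $c\|\nabla\psi\|_{L^2(X)}$ to $|\Psi(a+)|$.
There are $2^{k-1}$ such pieces, and the other endpoint is treated in the same way. Thus
$$
\Big|\big[\Phi'\Psi\big]_a^{a+\ell_k}\Big|\le c\lambda2^{k/2}\|\nabla\psi\|_2
=c\ell_k^{-1/2}\lambda|\Gamma|^{1/2}\|\nabla\psi\|_2.
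$$
Finally, by (\ref{neutral}),
$$
\lambda^2\Big|\int_\Sigma\phi\psi\,(d\mu-dA)\Big|\le c\lambda^2\|\nabla(\phi\psi)\|_1
\le c\lambda^2|\Gamma|^{1/2}\big(\|\nabla\psi\|_2+\lambda\|\psi\|_2\big).
$$
Since $\lambda\le\pi j\ell_k^{-1/2}$, this proves (\ref{quasimode}).
$\qed$

\subsection{Approximate fixed points}

To a real sine polynomial $w(y)=\sum_{j\ge1}\alpha_j\sin\pi jy$ we associate
$$
\tilde w(y):=\sum_j\alpha_j\cos\pi jy,\qquad\gamma(y):=\sum_j\frac{\alpha_j}{\pi j}\sin\pi jy,
$$
so that $\gamma'=\tilde w$. For a regular loop $\Gamma$ of level $k$ put
$$
u_\Gamma:=\ell_k\ONE_\Gamma\,s_k\gamma(y_k).
$$
This is a Lipschitz function.
By Proposition~\ref{prop:loop} and linearity, for fixed $w$ and $k\to\infty$,
\begin{equation}\label{transplant}
\partial_xu_\Gamma=\ONE_\Gamma\,s_k\tilde w(y_k),\qquad
\big\|\sqrt Lu_\Gamma-\ONE_\Gamma\,s_kw(y_k)\big\|_1=o(|\Gamma|).
\end{equation}
The next lemma shows that $\partial_xu_\Gamma$ and $\sqrt Lu_\Gamma$ can be made almost equal.

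\begin{lemma}\label{lem:fixed}
For every $\delta>0$ there is a real sine polynomial $w$ with
$\|w\|_{L^2(0,1)}=1$ and $\|\tilde w-w\|_{L^2(0,1)}\le\delta$.
\end{lemma}

\noindent
{\bf Proof.}
The map $w\mapsto\tilde w$ extends to an isometry $S$ of the real space $L^2(0,1)$
whose range is orthogonal to the constant function $1$.
Hence $1,S1,S^21,\dots$ are orthonormal.
The unit vector $w_K:=K^{-1/2}\sum_{i<K}S^i1$ satisfies $\|Sw_K-w_K\|=(2/K)^{1/2}$.
Take $K$ large and approximate $w_K$ by sine polynomials.
$\qed$

\section{Riesz products and proof of the main results}\label{sec:products}

\subsection{The basic example}

\begin{theorem}\label{thm:example}
For every $T\ge1$ there are a compactly supported Lipschitz function $u$ and a bounded function $b$ on $\Sigma$ such that
$$
\|\sqrt Lu\|_1+\|\nabla u\|_1\le c,\qquad\|b\|_\BMO\le c\sqrt T,\qquad\int_\Sigma b\,\sqrt Lu\,d\mu\ge T/2,
$$
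where $c$ is independent of $T$.
\end{theorem}

We first fix the parameters.
Let $w$ be given by Lemma~\ref{lem:fixed} with $\delta=e^{-T}$.
Choose $N$ so large that $\eps:=(T/N)^{1/2}$ satisfies $\eps\|w\|_\infty\le1$.
The last parameter is an integer $m\to\infty$.
The symbol $o(1)$ refers to this limit with $T,w,N$ fixed, and the constants $c$ do not depend on $T,w,N,m$.
Unless stated otherwise, $k$ runs over $m+1,\dots,m+N$. Define on $\Sigma$
$$
\xi_k:=\eps s_kw(y_k),\qquad\tilde\xi_k:=\eps s_k\tilde w(y_k),\qquad b:=\sum_k\xi_k,
$$
$$
F_k:=\prod_{k<j\le m+N}(1+\xi_j),\qquad F:=\prod_k(1+\xi_k).
$$
Then $F\ge0$ and
\begin{equation}\label{telescope}
F-1=\sum_kF_k\xi_k.
\end{equation}
Let $U$ be a cell of level $m+N+1$.

\begin{lemma}\label{lem:independent}
We have
$$
\int_U|F-1|\,d\mu\le(2+o(1))|U|,\qquad
\int_U\Big|\sum_kF_k\tilde\xi_k\Big|\,d\mu\le(3+o(1))|U|,
$$
and $\int_U(F-1)b\,d\mu=(T+o(1))|U|$.
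\end{lemma}

\noindent
{\bf Proof.}
The cells of level $m$ in $U$ have equal measure.
They are indexed by the signs $s_m,\dots,s_{m+N}$ and by the digits $d_i\in\{0,\dots,q_i-1\}$, $m\le i\le m+N$,
where $\sum_id_i\ell_i$ is the distance in $x$ from the left end of $U$ to the left end of the cell.
Each combination occurs exactly once, and on the cell $|y_k-d_{k-1}/q_{k-1}|\le1/q_{k-1}$.
So the mean over $U$ of a fixed continuous function of the variables $y_k,s_k$ is, up to $o(1)$, a Riemann sum.
It converges to the expectation $\E$ in the model where the $y_k$ are uniform on $[0,1]$,
the $s_k$ are uniform on $\{\pm1\}$, and all are independent.

In this model the $\xi_k$ are independent, $\E\xi_k=0$, and $\E\xi_k^2=\eps^2$.
Hence $\E F=1$, $\E|F-1|\le2$, and
$$
\E(F-1)b=\sum_k\E\,\xi_k(1+\xi_k)=N\eps^2=T.
$$
The variable $F_k(\tilde\xi_k-\xi_k)$ is odd in $s_k$ and does not depend on $s_i$ for $i<k$.
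These variables are therefore orthogonal, and
$$
\E\Big|\sum_kF_k(\tilde\xi_k-\xi_k)\Big|^2\le N(1+\eps^2)^N\eps^2\delta^2\le Te^Te^{-2T}\le1.
$$
Together with (\ref{telescope}) this gives $\E|\sum_kF_k\tilde\xi_k|\le3$.
$\qed$

\begin{lemma}\label{lem:BMO}
If $m$ is large, then $\|b\|_\BMO\le c\sqrt T$.
\end{lemma}

\noindent
{\bf Proof.}
The functions $s_k$ and $y_k$ are discontinuous only where $x\in\ell_k\Z$, and $w(0)=w(1)=0$.
So $\xi_k$ is Lipschitz on $\Sigma$ with constant at most $c\|w'\|_\infty/\ell_k$.
In particular, the oscillation of $b$ on balls of radius at most $1$ is $o(1)$.
Every larger ball lies in a box of comparable measure.
It therefore suffices to bound the mean oscillation of $b$ on a box $\Omega$ over $r$ integers.
We split the sum defining $b$ into three parts.

If $k\ge k(r)+2$, then $r<\ell_{k-1}$, and the oscillation of $\xi_k$ on $\Omega$ is at most
$c\|w'\|_\infty/q_{k-1}=o(1)$. There are at most $N$ such terms.

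The terms with $k=k(r)$ and $k=k(r)+1$ are bounded by $1$.

If $k<k(r)$, then $\Omega$ is $\tau_k$-invariant.
Since $\tau_k$ changes the sign of $\xi_k$ and preserves $\xi_j$ for $j\ne k$,
these terms are orthogonal in $L^2(\Omega)$.
The cells $Q$ of level $k$ that meet $\Omega$ occupy the sheets of $\Omega$ over an interval of length at most
$r+2\ell_k\le2r$. Their total measure is thus at most $2|\Omega|$.
By Riemann sums, $\int_Q\xi_k^2\,d\mu=(1+o(1))\eps^2|Q|$. Hence
$$
\frac1{|\Omega|}\int_\Omega\Big|\sum_{k<k(r)}\xi_k\Big|^2d\mu\le(2+o(1))N\eps^2\le3T.
$$
The three estimates prove the lemma.
$\qed$

\medskip

\noindent
{\bf Proof of Theorem~\ref{thm:example}.}
On a loop $\Gamma$ of level $k$, the signs $s_j$ with $j>k$ are constant and the $y_j$ with $j>k$ vary by at most $1/q_k$.
So the oscillation of $F_k$ on $\Gamma$ is $o(1)$.
Let $c_\Gamma:=\inf_\Gamma F_k\in[0,2^N]$ and define
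$$
u:=\sum_k\sum_\Gamma\eps c_\Gamma u_\Gamma,
$$
where the inner sum is over the regular loops of level $k$ contained in $U$.
For each $k$ these loops are disjoint and cover $U$ up to a set of measure $o(|U|)$.
The functions $F_k,\xi_k,\tilde\xi_k$ are bounded independently of $m$.
We add up the estimates (\ref{transplant}) over all the loops and use (\ref{telescope}). This gives
\begin{equation}\label{approx}
\big\|\sqrt Lu-(F-1)\ONE_U\big\|_1=o(|U|),\qquad
\Big\|\partial_xu-\ONE_U\sum_kF_k\tilde\xi_k\Big\|_1=o(|U|).
\end{equation}
As $u$ does not depend on $\theta$, we have $|\nabla u|=\omega^{-1/2}|\partial_xu|\le c|\partial_xu|$.
Also $\|b\|_\infty\le N$.
Hence (\ref{approx}) and Lemma~\ref{lem:independent} yield, for large $m$,
$$
\|\sqrt Lu\|_1+\|\nabla u\|_1\le c|U|,\qquad\int_\Sigma b\,\sqrt Lu\,d\mu\ge T|U|/2.
$$
We divide $u$ by $|U|$ and apply Lemma~\ref{lem:BMO}.
$\qed$

\subsection{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:BMO}}

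Set $M:=\Sigma\times\R^{n-2}$.
For $n=2$, parts (a) and (b) follow from Propositions~\ref{prop:PI}, \ref{prop:lipschitz} and \ref{prop:CJKS}.
Balls in a product are comparable to products of balls, and the heat kernel of a product is the product of the heat kernels.
So (\ref{doubling}), (\ref{poincare}) and (\ref{gradient}) pass to $M$, which gives (a) and (b) for all $n$.

We next check that Theorem~\ref{thm:example} holds on $M$ for $n\ge3$, with $T/3$ in place of $T/2$.
Take $0\le\chi\in C_c^\infty(\R^{n-2})$ with integral $1$, and put $\chi_R(y):=R^{2-n}\chi(y/R)$.
Denote the Laplacian of $M$ by $L_M$ and that of $\Sigma$ by $L$.
The formula $\sqrt\lambda=(2\sqrt\pi)^{-1}\int_0^\infty(1-e^{-t\lambda})t^{-3/2}dt$ gives
$$
\sqrt{L_M}(u\otimes\chi_R)-(\sqrt Lu)\otimes\chi_R
=\frac1{2\sqrt\pi}\int_0^\infty e^{-tL}u\otimes(\chi_R-e^{t\Delta}\chi_R)\,\frac{dt}{t^{3/2}}.
$$
Since $\|\chi_R-e^{t\Delta}\chi_R\|_1\le c\min\{t/R^2,1\}$, the right-hand side has $L^1$ norm at most $c\|u\|_1/R$.
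Moreover,
$$
\|\nabla(u\otimes\chi_R)\|_1\le\|\nabla u\|_1+c\|u\|_1/R,\qquad
\|b\otimes1\|_{\BMO(M)}\le c\|b\|_{\BMO(\Sigma)}.
$$
So the pair $u\otimes\chi_R$, $b\otimes1$ has the required properties when $R$ is large.

Now let $n\ge2$, let $u,b$ be such a pair on $M$, and put $f:=\sqrt{L_M}\,u$.
Then $f\in H^1\cap L^2$ by Lemma~\ref{lem:tail}, and $\cR f=\nabla u$.
Thus $\|f\|_1+\|\cR f\|_1\le c$, whereas (\ref{duality}) gives
$$
\|f\|_{H^1}\ge c'\sqrt T.
$$
As $T$ is arbitrary, (\ref{failure}) follows.
Both $H^1_\cR$ and $H^1$ are Banach spaces continuously embedded in $L^1$.
If $H^1_\cR$ were contained in $H^1$, the inclusion would be bounded by the closed graph theorem,
contrary to (\ref{failure}).
This proves (c).

Finally, by the uniform boundedness principle, some $b\in\BMO=(H^1)^*$ is unbounded on the set of functions in (\ref{failure}).
A functional of the form given in Corollary~\ref{cor:BMO} is bounded on that set by $\|b_0\|_\infty+\|Y\|_\infty$.
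This proves the corollary.
$\qed$

\begin{remark}
{\rm
The construction needs loops at infinitely many scales, and $\Sigma$ has infinite genus.
It does not decide whether Riesz transforms characterize $H^1$ for uniformly elliptic
divergence form operators on $\R^n$ with bounded measurable coefficients.
}
\end{remark}

\end{document}
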